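\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var_\gamma}
\DeclareMathOperator{\cov}{cov_\gamma}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\title{On the fluctuations of empirical optimal transport couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
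\maketitle

\begin{abstract}
We study the optimal coupling between two independent samples of size $n$ in $\R^d$. We show that its integrals against smooth test functions concentrate at the parametric rate, up to a logarithm, in every dimension and with no smoothness assumption on the transport map. The bound is uniform along an entropic regularization of the assignment problem and includes the unregularized case. When the map is smooth, we remove the logarithm, prove a central limit theorem in every dimension, and identify the order of the bias. For such statistics the curse of dimensionality is therefore entirely a matter of bias. We apply these results to transfer learning.
\end{abstract}

\section{Introduction}

Given probability measures $\mu$ and $\nu$ on $\R^d$, optimal transport (OT) selects a joint distribution by solving
\[
\min_{\pi\in\Pi(\mu,\nu)}\int\|x-y\|^2\ud\pi(x,y)\,,
\]
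where $\Pi(\mu,\nu)$ is the set of couplings. When $\mu$ has a density, the minimizer $\pi_0$ is unique and is carried by the graph of the Brenier map $T$.

In applications one only has independent i.i.d.\ samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$, with empirical measures $\mu_n$ and $\nu_n$. Transport between them is an assignment problem, with solution
\[
\sigma_n:=\operatorname*{argmin}_{\sigma\in\Sigma_n}\sum_{i=1}^n\|X_i-Y_{\sigma(i)}\|^2\,,\qquad
\pi_n:=\frac1n\sum_{i=1}^n\delta_{(X_i,Y_{\sigma_n(i)})}\,.
\]
The matched pairs are then treated as if they had been observed together. One computes from them a correlation, a regression coefficient, or the risk of a predictor trained on transferred labels~\cite{CFTR17}. All of these are built from averages $\pi_n(\phi)=\int\phi\ud\pi_n$.

How such averages behave in high dimension has been unclear. Even for a smooth map, $Y_{\sigma_n(i)}$ lies at a distance of order $n^{-1/d}$ from $T(X_i)$~\cite{HR21,MBNW24}. Entropic regularization, with a penalty of strength $1/\eta$, restores parametric rates for the cost~\cite{GCB19,MN19}. Rigollet and Stromme~\cite{RS22} proved that it does so for the coupling as well: its integral against a bounded function is subGaussian at scale $1/\sqrt n$, like an average of independent variables. Their constant is exponential in $\eta$, and they asked for a better dependence. Later bounds are polynomial in $\eta$, with an exponent that grows with the intrinsic dimension~\cite{Str23,GNS26}. None of them survives the limit $\eta\to\infty$.

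In this work we show that the parametric concentration of the coupling does not require regularization. Suppose that $\mu$ and $\nu$ have densities bounded above and below on convex bodies. Then for $\phi$ of class $C^2$, with probability at least $1-5e^{-t^2}$,
\begin{equation}\label{eq:intro}
|\pi_n(\phi)-\E\pi_n(\phi)|\lesssim t\,\|\phi\|_{C^2}\sqrt{\frac{d\log n}{n}}\,.
\end{equation}
The same bound holds, with the same constant, for Schr\"odinger's finite-particle coupling at every value of $\eta$. If $T$ is smooth, we prove more: $\sqrt n\,(\pi_n(\phi)-\E\pi_n(\phi))$ is asymptotically normal in every dimension, with an explicit variance. For $d\ge3$ the bias is $O(n^{-2/d})$, and this order is attained.

Statements of this kind are known for the optimal \emph{value}. Del Barrio and Loubes~\cite{dBL19} proved a central limit theorem for it around its mean in all dimensions, and its finer fluctuations when $\mu=\nu$ is uniform on the torus are studied in~\cite{FM26,Fen26}. The value is a stable quantity: moving one observation changes it by $O(1/n)$. The \emph{optimizer} has no such stability, since moving one observation can reassign a long chain of others.

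Accordingly, limit theorems for optimizers have required additional structure; see the survey~\cite{dBGLR25}. They cover dimension one, finite or semi-discrete problems~\cite{KMZ22,SGK24}, fixed regularization~\cite{GLN22,GKRS24,HLP24}, and kernel-smoothed maps on the torus~\cite{MBNW23}. The closest result is that of Gonz\'alez-Sanz, Mordant and Sheng~\cite{GMS26}. For known $\mu$ and a smooth map, they prove a central limit theorem for the empirical potential when $d\le3$, and the rate $n^{-2/d}$, up to logarithms, when $d\ge4$. To our knowledge, neither a bound of the form~\eqref{eq:intro} nor a limit law for $\pi_n(\phi)$ was known for continuous measures in dimension $d\ge4$.

Our proofs use entropy as a tool. We replace $\sigma_n$ by a Gibbs measure on permutations, whose partition function is a permanent. Alexandrov's inequality for permanents implies that the partners of two sample points are negatively correlated, once the positions of these points are averaged. Consequently, averaging over $m$ observations divides the squared influence of each of them by $m$, and summing $1/m$ along a martingale gives~\eqref{eq:intro}. Three ingredients are borrowed. The consequence of Alexandrov's inequality in Lemma~\ref{lem:logper} is classical~\cite{Bap88}. The use of the Brascamp--Lieb inequality with a transport potential as weight is due to Delalande and M\'erigot~\cite{DM23}. The linearized equation that defines the limiting variance appears in~\cite{MBNW23,GMS26}.

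Section~\ref{sec:prelim} sets up the problem and section~\ref{sec:main} states the results. Section~\ref{sec:proofs} contains the proofs, except for the tail bound and two lemmas, which are in the appendix.

\medskip
\noindent{\sc Notation.} We take $n\ge2$ and write $\Sigma_n$ for the permutations of $[n]=\{1,\dots,n\}$. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for matrices. We put $\|\phi\|_{C^2}=\max(\sup|\phi|,\sup\|\nabla\phi\|,\sup\|\nabla^2\phi\|)$, and $\|\phi\|_{C^{2,\alpha}}$ adds the $\alpha$-H\"older seminorm of $\nabla^2\phi$. The symbols $\E$ and $\Var$ refer to the randomness of the samples. Under Assumption~\ref{as:1} alone, $\lesssim$ hides constants that depend only on the parameters $\kappa$ and $\rho$ introduced there. Under Assumption~\ref{as:2} they may depend on $\mu$, $\nu$ and $\alpha$. They never depend on $n$, $\eta$ or $\phi$.

\section{Preliminaries on the assignment problem}\label{sec:prelim}

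The following assumption is in force throughout.

\begin{assumption}\label{as:1}
The supports $\Omega$ and $\Omega'$ of $\mu$ and $\nu$ are convex bodies contained in $\{\|x\|\le1/2\}$, and each contains a ball of radius $\rho>0$. Each measure has a density whose supremum on its support is at most $\kappa$ times its infimum.
\end{assumption}

The densities need not be continuous. Some assumption is necessary: if $\mu$ and $\nu$ live on orthogonal lines, every coupling is optimal. Under Assumption~\ref{as:1}, distinct permutations have distinct costs almost surely, so $\sigma_n$ is well defined.

\subsection{Entropic regularization}

For $\eta\in(0,\infty)$ define a probability measure on $\Sigma_n$, and the associated coupling, by
\[
\gamma(\sigma)\propto\exp\Big(-\eta\sum_{i=1}^n\|X_i-Y_{\sigma(i)}\|^2\Big)\,,\qquad
\pi_{n,\eta}:=\sum_{\sigma\in\Sigma_n}\gamma(\sigma)\,\frac1n\sum_{i=1}^n\delta_{(X_i,Y_{\sigma(i)})}\,.
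\]
This describes $n$ Brownian particles conditioned on their unlabeled initial and final positions. It was studied as an estimator of the Schr\"odinger coupling in~\cite{PW20,HLP24}. It differs from the Sinkhorn coupling used in~\cite{RS22}, in that the entropy penalty bears on the law of the permutation rather than on the coupling. As $\eta\to\infty$ we have $\pi_{n,\eta}\to\pi_n$ almost surely, and we set $\pi_{n,\infty}:=\pi_n$.

We also need small perturbations of the cost. Put $\beta:=2\eta$ and $s_0(x,y):=x\cdot y$. Call a function $s$ on $\Omega\times\Omega'$ \emph{admissible} if $\|s-s_0\|_{C^2}\le1/2$. Then
\begin{equation}\label{eq:adm}
|s|\le\tfrac34\,,\quad\|\nabla_xs\|\le1\,,\quad\|\nabla^2_{xx}s\|\le\tfrac12\,,\quad
\|\nabla_xs(x,y)-\nabla_xs(x,y')\|\ge\tfrac12\|y-y'\|\,,
\end{equation}
and likewise with $x$ and $y$ exchanged. For a function $f$ on $\Omega\times\Omega'$, let $S_f(\sigma):=\sum_if(X_i,Y_{\sigma(i)})$. An admissible $s$ defines a Gibbs measure $\gamma\propto e^{\beta S_s}$, which is the one above when $s=s_0$, and a free energy
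\[
G:=\frac1\beta\log\sum_{\sigma\in\Sigma_n}e^{\beta S_s(\sigma)}=\frac1\beta\log\per\big(e^{\beta s(X_i,Y_j)}\big)_{i,j}\,.
\]
We write $\langle\cdot\rangle$, $\var$ and $\cov$ for moments under $\gamma$, with the samples held fixed. With $\xi_i:=\nabla_xs(X_i,Y_{\sigma(i)})$ and $f\in C^1$, direct differentiation gives
\begin{gather}
\nabla_{X_i}G=\langle\xi_i\rangle\,,\qquad
\nabla^2_{X_i}G=\langle\nabla^2_{xx}s(X_i,Y_{\sigma(i)})\rangle+\beta\cov(\xi_i,\xi_i)\,,\label{eq:dG}\\
\nabla_{X_i}\langle S_f\rangle=\langle\nabla_xf(X_i,Y_{\sigma(i)})\rangle+\beta\cov(S_f,\xi_i)\,.\label{eq:dS}
\end{gather}

\subsection{Quantities of interest}\label{sec:quantities}

The limit theorem, but not the concentration bounds, uses the regularity of the population problem.

\begin{assumption}\label{as:2}
For some $\alpha\in(0,1)$, the boundaries of $\Omega$ and $\Omega'$ are $C^{2,\alpha}$, the densities are $C^{1,\alpha}$ up to the boundary, and the Brenier map $T=\nabla\Psi$ is a $C^{2,\alpha}$ diffeomorphism from $\Omega$ onto $\Omega'$.
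\end{assumption}

This holds for smooth positive densities on smooth uniformly convex bodies~\cite{Caf96,Urb97}. The matrix $M(x):=(\nabla T(x))^{-1}$ is then symmetric and uniformly positive definite.

\paragraph{Influence functions.} Let $\phi\in C^{2,\alpha}$. Write $\varrho$ for the density of $\mu$ and $N$ for the outer normal of $\Omega$, and put $w(x):=\nabla_y\phi(x,T(x))$. By Schauder theory and the Fredholm alternative~\cite[Section 6.7]{GT01}, the problem
\begin{equation}\label{eq:pde}
\dv\big(\varrho\,(w-M\nabla u)\big)=0\ \text{ in }\Omega\,,\qquad(w-M\nabla u)\cdot N=0\ \text{ on }\partial\Omega
\end{equation}
has a unique solution with $\mu(u)=0$, and $\|u\|_{C^{2,\alpha}}\lesssim\|\phi\|_{C^{2,\alpha}}$. Define
\[
\phi_1(x):=\phi(x,T(x))-u(x)\,,\qquad\phi_2:=u\circ T^{-1}\,,\qquad
\varsigma^2(\phi):=\Var_\mu(\phi_1)+\Var_\nu(\phi_2)\,.
\]

\paragraph{Resolution.} Let $r_n$ equal $1/n$ if $d=1$, $(\log n)/n$ if $d=2$, and $n^{-2/d}$ if $d\ge3$. Under Assumption~\ref{as:2} one has $\E W_2^2(\nu_n,\nu)\lesssim r_n$; see~\cite[Theorem 1.1]{dBGLR25} and the references there. We put
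\[
r_{n,\eta}:=r_n+\frac{\log n}{\eta}\,.
\]

\subsection{Three classical inequalities}

\paragraph{Alexandrov~\cite{Ale38,Ego81}.} Fix $n-2$ vectors in $(0,\infty)^n$. Let $Q(\ba,\bb)$ be the permanent of the matrix whose rows are $\ba$, $\bb$ and these vectors. Then $Q(\ba,\bb)^2\ge Q(\ba,\ba)\,Q(\bb,\bb)$ for all $\ba\in(0,\infty)^n$ and $\bb\in\R^n$.

\paragraph{Brascamp--Lieb~\cite{BL76,KM17}.} Let $U$ be $C^2$ on a convex body with $\nabla^2U\succ0$, and let $\mu_U\propto e^{-U}\ud x$ on that body. Then $\Var_{\mu_U}(H)\le\int\nabla H\cdot(\nabla^2U)^{-1}\nabla H\ud\mu_U$ for all $H\in C^1$.

\paragraph{Freedman~\cite{Fre75}.} Consider a martingale started at $0$ whose increments are bounded by $B$. The probability that its absolute value reaches $z$ while its predictable quadratic variation is at most $V$ is at most $2\exp(-z^2/(2V+2Bz/3))$.

\section{Main results}\label{sec:main}

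\subsection{Fluctuations of the coupling}

\paragraph{Variance.} Our first result needs only Lipschitz test functions.

\begin{theorem}\label{thm:var}
For every $\eta\in(0,\infty]$ and every Lipschitz function $\phi$,
\[
\Var\big(\pi_{n,\eta}(\phi)\big)\lesssim\Lip(\phi)^2\,\frac{d\log n}{n}\,.
\]
\end{theorem}

The dimension enters as a factor and not in the exponent, and $\eta$ does not enter at all. A test function that depends only on $x$ shows that the order $1/n$ cannot be improved. We do not know whether the logarithm is needed under Assumption~\ref{as:1} alone.

\paragraph{Tails.} For $C^2$ test functions the deviations are subGaussian. Moreover, the conclusion does not depend on solving the assignment problem exactly.

\begin{theorem}\label{thm:tail}
Let $\|\phi\|_{C^2}\le1$ and $t>0$. For every $\eta\in(0,\infty]$, with probability at least $1-5e^{-t^2}$,
\[
|\pi_{n,\eta}(\phi)-\E\pi_{n,\eta}(\phi)|\lesssim t\sqrt{\frac{d\log n}{n}}\,.
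\]
For every $\varepsilon\ge0$, with probability at least $1-5e^{-t^2}$, all couplings $\pi\in\Pi(\mu_n,\nu_n)$ whose cost exceeds that of $\pi_n$ by at most $\varepsilon$ satisfy
\[
|\pi(\phi)-\E\pi_n(\phi)|\lesssim t\sqrt{\frac{d\log n}{n}}+\sqrt{d\varepsilon}\,.
\]
\end{theorem}

The relative entropy of $\pi_n$ with respect to $\mu_n\otimes\nu_n$ is $\log n$, so the Sinkhorn coupling satisfies the second statement with $\varepsilon=(\log n)/\eta$. It therefore concentrates at the rate in~\eqref{eq:intro} once $\eta\ge n$. Our method does not give this rate for the Sinkhorn coupling at smaller $\eta$, and it uses the fact that the two samples have the same size.

\paragraph{Limit law.} When the Brenier map is smooth, $\pi_n(\phi)$ is a sum of independent variables plus a deterministic shift, up to an error of lower order.

\begin{theorem}\label{thm:clt}
Suppose that Assumption~\ref{as:2} holds and that $\|\phi\|_{C^{2,\alpha}}\le1$. For every $d\ge1$ and $\eta\in(0,\infty]$,
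\[
\pi_{n,\eta}(\phi)-\pi_0(\phi)=(\mu_n-\mu)(\phi_1)+(\nu_n-\nu)(\phi_2)+R_n\,,
\]
where
\[
|\E R_n|\lesssim r_{n,\eta}\,,\qquad\Var(R_n)\lesssim\frac{r_{n,\eta}\log n}{n}\,.
\]
In particular, if $\eta=\infty$, or more generally if $\eta/(\log n)^2\to\infty$, then
\[
\sqrt n\,\big(\pi_{n,\eta}(\phi)-\E\pi_{n,\eta}(\phi)\big)\Longrightarrow\mathcal N\big(0,\varsigma^2(\phi)\big)\,.
\]
If $d\le3$, then $\sqrt n\,(\pi_n(\phi)-\pi_0(\phi))$ has the same limit.
\end{theorem}

For $d\ge3$ the bias of $\pi_n(\phi)$ is thus $O(n^{-2/d})$, the square of the distance between matched points and their ideal positions. This order is attained. For $\phi(x,y)=\|y-T(x)\|^2$ we have $\pi_0(\phi)=0$, while
\[
\E\pi_n(\phi)\ge\E\min_j\|Y_j-T(X_1)\|^2\gtrsim n^{-2/d}\,.
\]
So the centering at the mean cannot be dropped when $d\ge4$. A similar split between a slow bias and root-$n$ fluctuations is known for nearest-neighbor matching~\cite{AI06}, where, unlike here, each match is determined locally.

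\subsection{Application to transfer learning}

We consider the model of~\cite{RS22} without regularization. Each $Y_j$ comes with a label $A_j\sim q(\cdot\,|\,Y_j)$, drawn independently given the samples, and the $X_i$ are unlabeled. The unobserved label of $X$ has law $q(\cdot\,|\,T(X))$. A predictor is identified with its loss function $\ell(x,a)\in[-1,1]$. Its risk, and its empirical risk on the transferred labels, are
\[
L(\ell):=\pi_0(\phi_\ell)\,,\qquad L_n(\ell):=\frac1n\sum_{i=1}^n\ell(X_i,A_{\sigma_n(i)})\,,\qquad
\text{where}\quad\phi_\ell(x,y):=\int\ell(x,a)\,q(\mathrm da\,|\,y)\,.
\]
Let $\tau_\ell(x,y)$ denote the variance of $\ell(x,A)$ for $A\sim q(\cdot\,|\,y)$.

\begin{theorem}\label{thm:transfer}
If $\|\phi_\ell\|_{C^2}\le1$, then for all $t>0$, with probability at least $1-7e^{-t^2}$,
\[
|L_n(\ell)-\E L_n(\ell)|\lesssim t\sqrt{\frac{d\log n}{n}}\,.
\]
Suppose further that Assumption~\ref{as:2} holds. If $\hat\ell$ minimizes $L_n$ over a finite class $\mathcal L$ whose members satisfy $\|\phi_\ell\|_{C^{2,\alpha}}\le1$, then
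\[
\E L(\hat\ell)-\min_{\ell\in\mathcal L}L(\ell)\lesssim r_n+\sqrt{\frac{\log n\,\log(2|\mathcal L|)}{n}}\,.
\]
For each such $\ell$ with $\tau_\ell$ continuous, $\sqrt n\,(L_n(\ell)-\E L_n(\ell))\Rightarrow\mathcal N\big(0,\varsigma^2(\phi_\ell)+\pi_0(\tau_\ell)\big)$.
\end{theorem}

Up to $\sqrt{\log n}$, the second term of the excess risk is the usual bound for a learner who observes the true labels. The additional price of not observing them is the term $r_n$, which does not depend on the size of the class.

\section{Proofs}\label{sec:proofs}

We work with $\eta<\infty$. All constants are independent of $\eta$, so the moment bounds pass to $\eta=\infty$ by bounded convergence at fixed $n$.

\subsection{Structural results on the Gibbs measure}

In this subsection $s$ is any admissible function. We start from the structure of the permanent as a function of two of its rows.

\begin{lemma}\label{lem:logper}
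Let $Q$ be as in Alexandrov's inequality. There are a linear form $l$, positive on $(0,\infty)^n$, and a smooth map $\theta$ from $(0,\infty)^n$ to the open unit ball of $\R^n$ such that
\[
\log Q(\ba,\bb)=\log l(\ba)+\log l(\bb)-\sum_{k\ge1}\frac1k\,\theta(\ba)^{\otimes k}\cdot\theta(\bb)^{\otimes k}\,.
\]
The series converges with all its derivatives, uniformly on compact subsets of $(0,\infty)^n\times(0,\infty)^n$.
\end{lemma}

\begin{proof}
Let $\mathbf 1$ be the all-ones vector and put $l(\ba):=Q(\ba,\mathbf 1)/\sqrt{Q(\mathbf 1,\mathbf 1)}$. By Alexandrov's inequality, the symmetric bilinear form $l(\ba)l(\bb)-Q(\ba,\bb)$ is positive semidefinite. It therefore equals $P\ba\cdot P\bb$ for some matrix $P$. Set $\theta(\ba):=P\ba/l(\ba)$, so that $Q(\ba,\bb)=l(\ba)l(\bb)(1-\theta(\ba)\cdot\theta(\bb))$. Since $Q(\ba,\ba)>0$ we have $\|\theta(\ba)\|<1$, and it remains to expand the logarithm.
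\end{proof}

\begin{prop}[Negative correlation]\label{prop:neg}
Let $\psi$ be bounded and measurable, and put $\psi_i:=\psi(X_i,Y_{\sigma(i)})$. Let $I\subset[n]$, and let $\E^I$ integrate over $(X_i)_{i\in I}$ with all other observations fixed. Then
\[
\E^I\var\Big(\sum_{i\in I}\psi_i\Big)\le\sum_{i\in I}\E^I\var(\psi_i)\,.
\]
The same holds with the roles of the two samples exchanged.
\end{prop}

\begin{proof}
Take $i\ne j$ in $I$ and fix all observations except $X_i=x$ and $X_j=x'$. Let $Q$ be the permanent of $(e^{\beta s(X_k,Y_p)})_{k,p}$ as a function of rows $i$ and $j$. Put
\[
\ba_\lambda(x):=\big(e^{\beta s(x,Y_p)+\lambda\psi(x,Y_p)}\big)_{p\in[n]}\,,\qquad
w_k(x):=\partial_\lambda\,\theta(\ba_\lambda(x))^{\otimes k}\big|_{\lambda=0}\,.
\]
For $|\lambda|\le1$ the vectors $\ba_\lambda(x)$ stay in a compact subset of $(0,\infty)^n$. Lemma~\ref{lem:logper} gives
\[
\cov(\psi_i,\psi_j)=\partial_\lambda\partial_{\lambda'}\log Q\big(\ba_\lambda(x),\ba_{\lambda'}(x')\big)\Big|_{\lambda=\lambda'=0}=-\sum_{k\ge1}\frac1k\,w_k(x)\cdot w_k(x')\,.
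\]
The integral of this against $\mu\otimes\mu$ is $-\sum_kk^{-1}\|\mu(w_k)\|^2\le0$. Expanding the variance proves the claim. The permanent is invariant under transposition, which gives the last statement.
\end{proof}

The next bound says that thermal fluctuations are of order $1/\beta$ per point, however large $\beta$ is.

\begin{prop}[Thermal variance]\label{prop:thermal}
For every Lipschitz function $f$,
\[
\frac\beta n\,\E\var(S_f)\le\beta\,\E\var\big(f(X_1,Y_{\sigma(1)})\big)\lesssim d\Lip(f)^2\,.
\]
\end{prop}

\begin{proof}
The first inequality is Proposition~\ref{prop:neg}. Write a variance as half the mean squared difference of two independent copies. The last inequality in~\eqref{eq:adm}, and then~\eqref{eq:dG}, give
\[
\beta\var\big(f(X_1,Y_{\sigma(1)})\big)\le4\Lip(f)^2\,\beta\tr\cov(\xi_1,\xi_1)\le4\Lip(f)^2\Big(\Delta_{X_1}G+\frac d2\Big)\,.
\]
Since $\|\nabla_{X_1}G\|\le1$, the divergence theorem gives $\int_\Omega\Delta_{X_1}G\ud X_1\le|\partial\Omega|$. If $x_0$ is the center of a ball of radius $\rho$ in $\Omega$, then $d\,|\Omega|=\int_{\partial\Omega}(x-x_0)\cdot N\ge\rho\,|\partial\Omega|$. The left-hand side of the display is nonnegative and the density of $\mu$ is at most $\kappa/|\Omega|$. Its expectation is therefore at most $4\kappa\Lip(f)^2\,d\,(1/\rho+1/2)$.
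\end{proof}

We now reveal the observations one at a time, in the order $(Z_1,\dots,Z_{2n}):=(Y_1,\dots,Y_n,X_1,\dots,X_n)$. Let $\E_k$ be the conditional expectation given $Z_1,\dots,Z_k$. Let $m_k$ be the number of variables among $Z_k,\dots,Z_{2n}$ that belong to the same sample as $Z_k$, so that $\sum_k1/m_k\lesssim\log n$. Let $P_k\in\Omega\times\Omega'$ be the pair matched by $\sigma$ that contains $Z_k$. The following estimate is the core of the paper.

\begin{prop}[Influence of one observation]\label{prop:step}
For $f\in C^1$ and $k\in[2n]$,
\[
\E_{k-1}\big(\E_k\langle S_f\rangle-\E_{k-1}\langle S_f\rangle\big)^2\lesssim
\E_{k-1}\big\langle\|\nabla f(P_k)\|^2\big\rangle+\frac{\beta}{m_k}\,\E_{k-1}\var(S_f)\,.
\]
\end{prop}

\begin{proof}
We treat the case $Z_k=X_i$. The case of a $Y$ variable is identical, using the last statement of Proposition~\ref{prop:neg}. Fix $Z_1,\dots,Z_{k-1}$. Let $I$ index the $m=m_k$ unrevealed $X$ variables, and write $\E^x$ for $\E_{k-1}[\,\cdot\,|\,X_i=x]$. The left-hand side is $\Var_\mu(H)$, where $H(x):=\E^x\langle S_f\rangle$. By~\eqref{eq:dS}, $\nabla H=h_0+h_1$ with
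\[
h_0(x):=\E^x\langle\nabla_xf(P_k)\rangle\,,\qquad h_1(x):=\beta\,\E^x\cov(S_f,\xi_i)\,.
\]
Define also the positive semidefinite matrix $\Lambda(x):=\beta\,\E^x\cov(\xi_i,\xi_i)$. By exchangeability, $h_1$ and $\Lambda$ are unchanged if $i$ is replaced by any other index in $I$.

\emph{Step 1: a weighted Poincar\'e inequality.} Put $U(x):=\E^xG+\frac34\|x\|^2$. By~\eqref{eq:adm} and~\eqref{eq:dG}, $\nabla^2U\succeq\mathrm{Id}+\Lambda$, and the oscillation of $U$ on $\Omega$ is at most $2$. Hence $\sup(\mathrm d\mu/\mathrm d\mu_U)\cdot\sup(\mathrm d\mu_U/\mathrm d\mu)\le\kappa e^2$. Since $\Var_\mu(H)=\min_c\mu((H-c)^2)$, the Brascamp--Lieb inequality yields
\[
\Var_\mu(H)\le\kappa e^2\int\nabla H\cdot(\mathrm{Id}+\Lambda)^{-1}\nabla H\ud\mu\le2\kappa e^2\Big(\int\|h_0\|^2\ud\mu+J\Big)\,,
\]
where $J:=\int h_1\cdot(\mathrm{Id}+\Lambda)^{-1}h_1\ud\mu$. By Jensen's inequality, $\int\|h_0\|^2\ud\mu\le\E_{k-1}\langle\|\nabla f(P_k)\|^2\rangle$.

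\emph{Step 2: the gain of a factor $m$.} The vector field $V:=(\mathrm{Id}+\Lambda)^{-1}h_1$ is bounded and depends only on $Z_1,\dots,Z_{k-1}$. Put $\Theta:=\sum_{j\in I}V(X_j)\cdot\xi_j$. Exchangeability gives
\[
\beta\,\E_{k-1}\cov(S_f,\Theta)=m\int V\cdot h_1\ud\mu=mJ\,.
\]
Proposition~\ref{prop:neg}, applied to $\psi(x,y)=V(x)\cdot\nabla_xs(x,y)$, gives
\[
\beta\,\E_{k-1}\var(\Theta)\le m\int V\cdot\Lambda V\ud\mu\le mJ\,.
\]
By the Cauchy--Schwarz inequality, $(mJ)^2\le mJ\cdot\beta\,\E_{k-1}\var(S_f)$. Thus $J\le(\beta/m)\,\E_{k-1}\var(S_f)$, which completes the proof.
\end{proof}

\subsection{The variance bound}

Take $s=s_0$, so that $\langle S_f\rangle=n\,\pi_{n,\eta}(f)$. Sum Proposition~\ref{prop:step} over $k$, noting that each matched pair appears twice among the $P_k$. With the first inequality of Proposition~\ref{prop:thermal}, we find for $f\in C^1$ that
\begin{equation}\label{eq:master}
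n\Var\big(\pi_{n,\eta}(f)\big)\lesssim\E\pi_{n,\eta}(\|\nabla f\|^2)+\log n\cdot\beta\,\E\var\big(f(X_1,Y_{\sigma(1)})\big)\,.
\end{equation}
The second inequality of Proposition~\ref{prop:thermal} now proves Theorem~\ref{thm:var} for $C^1$ functions. A Lipschitz function is a uniform limit of smooth functions with no larger Lipschitz constant, so the general case follows.

\subsection{The limit law}

Throughout this subsection $s=s_0$, Assumption~\ref{as:2} holds, and $\|\phi\|_{C^{2,\alpha}}\le1$. Let $v:=w-M\nabla u$ be the vector field in~\eqref{eq:pde}. It is $C^1$, with norm $\lesssim1$. Define $\omega$ by the decomposition
\begin{equation}\label{eq:decomp}
\phi(x,y)=\phi_1(x)+\phi_2(y)+v(x)\cdot(y-T(x))+\omega(x,y)\,.
\end{equation}
Since $\nabla\phi_2(T(x))=M(x)\nabla u(x)$, both $\omega$ and $\nabla_y\omega$ vanish on the graph of $T$. Differentiating $\omega(x,T(x))=0$ shows that $\nabla_x\omega$ vanishes there too. The function $\omega$ is $C^1$, and $\nabla\omega$ is Lipschitz in $y$ with constant $\lesssim1$. Therefore
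\begin{equation}\label{eq:omega}
|\omega(x,y)|\lesssim\|y-T(x)\|^2\,,\qquad\|\nabla\omega(x,y)\|\lesssim\|y-T(x)\|\,.
\end{equation}
We have $\mu(\phi_1)+\nu(\phi_2)=\pi_0(\phi)$. Integrating~\eqref{eq:decomp} against $\pi_{n,\eta}$ thus gives the expansion in Theorem~\ref{thm:clt}, with
\[
R_n=\frac Wn+\pi_{n,\eta}(\omega)\,,\qquad W:=\sum_{i=1}^nv(X_i)\cdot\langle Y_{\sigma(i)}-T(X_i)\rangle\,.
\]
The next two lemmas are proved in Appendix~\ref{app:further}.

\begin{lemma}\label{lem:disp}
It holds that $\E\langle\|Y_{\sigma(1)}-T(X_1)\|^2\rangle\lesssim r_{n,\eta}$.
\end{lemma}

\begin{lemma}\label{lem:quartic}
It holds that $\beta\,\E\var\big(\omega(X_1,Y_{\sigma(1)})\big)\lesssim r_{n,\eta}$.
\end{lemma}

\paragraph{The quadratic term.} By~\eqref{eq:omega} and Lemma~\ref{lem:disp}, both $|\E\pi_{n,\eta}(\omega)|$ and $\E\pi_{n,\eta}(\|\nabla\omega\|^2)$ are $\lesssim r_{n,\eta}$. Inserting this and Lemma~\ref{lem:quartic} into~\eqref{eq:master} gives
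\[
\Var\big(\pi_{n,\eta}(\omega)\big)\lesssim\frac{r_{n,\eta}\log n}{n}\,.
\]

\paragraph{The linear term.} The same argument does not apply to $W$, because the gradient of $v(x)\cdot(y-T(x))$ is not small. We use instead that $v$ generates a flow that preserves $\mu$. Together with Lemma~\ref{lem:logper}, this makes the summands of $W$ negatively correlated.

\begin{prop}[Divergence-free statistics]\label{prop:sol}
It holds that $\E W=0$ and $\E W^2\lesssim n\,r_{n,\eta}$.
\end{prop}

\begin{proof}
Put $\cD:=v\cdot\nabla$. By~\eqref{eq:pde}, for all $g,g'\in C^1(\Omega)$,
\begin{equation}\label{eq:anti}
\mu(\cD g)=0\,,\qquad\text{and hence}\qquad\mu(g'\,\cD g)=-\mu(g\,\cD g')\,.
\end{equation}
Let $\tilde G:=G-\sum_i\Psi(X_i)$, and let $\cD_i$ denote $\cD$ acting on $X_i$. By~\eqref{eq:dG}, $W=\sum_i\cD_i\tilde G$. So $\E W=0$ by~\eqref{eq:anti}.

Take $i\ne j$ and fix all observations except $X_i=x$ and $X_j=x'$. By Lemma~\ref{lem:logper},
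\[
\tilde G=g(x)+g(x')-K(x,x')/\beta\,,
\]
where $g\in C^1$, and $K$ is a limit in $C^1$ of finite sums $\sum_pe_p(x)e_p(x')$ with smooth $e_p$. Expand $\cD_i\tilde G\,\cD_j\tilde G$ and integrate against $\mu\otimes\mu$. Terms with the factor $\cD g(x)$ vanish on integrating in $x'$, by~\eqref{eq:anti}. Terms with the factor $\cD g(x')$ vanish on integrating in $x$. What remains is $\beta^{-2}\iint\cD_iK\,\cD_jK\ud\mu\ud\mu$. For a finite sum, this double integral equals
\[
\sum_{p,p'}\mu(e_{p'}\,\cD e_p)\,\mu(e_p\,\cD e_{p'})=-\sum_{p,p'}\mu(e_{p'}\,\cD e_p)^2\le0\,,
\]
and the sign persists in the limit. Therefore $\E W^2\le n\,\E(\cD_1\tilde G)^2$. By Jensen's inequality and Lemma~\ref{lem:disp}, this is $\lesssim n\,r_{n,\eta}$.
\end{proof}

Combining the two terms proves the bounds on $\E R_n$ and $\Var(R_n)$. If $\eta/(\log n)^2\to\infty$, then $r_{n,\eta}\log n\to0$, so $\sqrt n\,(R_n-\E R_n)\to0$ in $L^2$. The limit law follows from the central limit theorem for the two independent averages. If $d\le3$ and $\eta=\infty$, then also $\sqrt n\,|\E R_n|\lesssim\sqrt n\,r_n\to0$. This proves Theorem~\ref{thm:clt}.

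\subsection{Proofs for transfer learning}

Given the two samples, $\sigma_n$ is fixed. Hence $L_n(\ell)-\pi_n(\phi_\ell)$ is conditionally an average of $n$ independent centered variables, each with range of length at most $2$. In particular $\E L_n(\ell)=\E\pi_n(\phi_\ell)$. Hoeffding's inequality and Theorem~\ref{thm:tail} give the first claim of Theorem~\ref{thm:transfer}.

For the second claim, write
\[
L(\hat\ell)-\min_{\ell}L(\ell)\le2\max_\ell|L_n(\ell)-\E L_n(\ell)|+2\max_\ell|\E\pi_n(\phi_\ell)-\pi_0(\phi_\ell)|\,.
\]
The expectation of the first maximum is bounded by the first claim and a union bound. The second maximum is $\lesssim r_n$ by Theorem~\ref{thm:clt}.

For the last claim, the conditional characteristic function of $\sqrt n\,(L_n(\ell)-\pi_n(\phi_\ell))$ at a fixed $z$ is $\exp(-z^2\pi_n(\tau_\ell)/2)+O(n^{-1/2})$. By Lemma~\ref{lem:disp}, uniform continuity of $\tau_\ell$ and the law of large numbers, $\pi_n(\tau_\ell)\to\pi_0(\tau_\ell)$ in probability. This term is thus asymptotically normal and asymptotically independent of the samples, and Theorem~\ref{thm:clt} concludes the proof.

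\appendix

\section{Proof of the tail bound}

We prove Theorem~\ref{thm:tail}. The martingale increments of $\langle S_\phi\rangle$ may be large, so we enclose it between difference quotients of the free energy, whose increments are bounded.

\subsection{Difference quotients}

For $|\lambda|\le1/2$ the function $s_0+\lambda\phi$ is admissible. Let $G(\lambda)$ be its free energy. This is a convex function of $\lambda$, with $G'=\langle S_\phi\rangle\in[-n,n]$ and $G''=\beta\var(S_\phi)$, and $G'(0)=n\,\pi_{n,\eta}(\phi)$. By Proposition~\ref{prop:thermal}, there is $C_0\lesssim1$ such that
\begin{equation}\label{eq:curv}
\E G''(\lambda)\le C_0\,dn\qquad\text{for all }|\lambda|\le1/2\,.
\end{equation}
Define $\Gamma_\delta:=G'(\delta)-G'(-\delta)$ for $0<\delta\le1/2$. For $0<\delta\le1/4$, define
\[
D^+_\delta:=\frac{G(2\delta)-G(\delta)}{\delta}\,,\qquad D^-_\delta:=\frac{G(-\delta)-G(-2\delta)}{\delta}\,.
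\]
Convexity and~\eqref{eq:curv} give
\begin{equation}\label{eq:sandwich}
D^-_\delta\le G'(0)\le D^+_\delta\,,\qquad\Gamma_\delta\le D^+_\delta-D^-_\delta\,,\qquad|\E D^\pm_\delta-\E G'(0)|\le2C_0\,dn\delta\,.
\end{equation}
By~\eqref{eq:adm}, changing one observation changes $G(\lambda)$ by at most $3/2$. The martingales $\E_kD^\pm_\delta$ therefore have increments bounded by $3/\delta$. Moreover, $D^\pm_\delta$ is the average of $G'$ over an interval of length $\delta$ inside $[-2\delta,2\delta]$. Jensen's inequality and Proposition~\ref{prop:step} give
\begin{equation}\label{eq:qv}
\E_{k-1}\big(\E_kD^\pm_\delta-\E_{k-1}D^\pm_\delta\big)^2\lesssim1+\frac{\E_{k-1}\Gamma_{2\delta}}{m_k\,\delta}\,.
\end{equation}

\subsection{Induction over scales}

Put $C_1:=\max(8,4C_0+2)$ and consider the events
\[
\mathcal A_\delta:=\Big\{\max_{0\le k\le2n}\E_k\Gamma_\delta\le C_1dn\delta\Big\}\,,\qquad
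\mathcal B_\delta:=\Big\{\max_\pm\max_{0\le k\le2n}|\E_kD^\pm_\delta-\E D^\pm_\delta|\le dn\delta\Big\}\,.
\]
By~\eqref{eq:sandwich}, $\mathcal B_\delta\subset\mathcal A_\delta$. Since $\Gamma_\delta\le2n$, the event $\mathcal A_\delta$ is certain when $\delta\ge1/4$.

On $\mathcal A_{2\delta}$, the predictable quadratic variation of each martingale is $\lesssim dn\log n$ by~\eqref{eq:qv}. Apply Freedman's inequality with $z=dn\delta$ and $B=3/\delta$. For a constant $c>0$ depending only on $\kappa$ and $\rho$, we get
\[
\p(\mathcal B_\delta^c)\le4e^{-\zeta}+\p(\mathcal A_{2\delta}^c)\,,\qquad\zeta:=\frac{c\,dn\delta^2}{\log n}\,.
\]
The last probability is zero if $2\delta\ge1/4$, and is at most $\p(\mathcal B^c_{2\delta})$ otherwise. Iterating gives $\p(\mathcal B_\delta^c)\le4\sum_{j\ge0}e^{-4^j\zeta}$. This is at most $5e^{-\zeta}$ when $\zeta\ge1$, and the bound $5e^{-\zeta}$ is trivial when $\zeta<1$.

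Set $\delta_t:=t\sqrt{(\log n)/(c\,dn)}$. We have shown that for each $\delta\in[\delta_t,1/4]$, with probability at least $1-5e^{-t^2}$,
\begin{equation}\label{eq:final}
\max_\pm\big|D^\pm_\delta-n\,\E\pi_{n,\eta}(\phi)\big|\le(2C_0+1)\,dn\delta\,.
\end{equation}
As $\eta\to\infty$, $G(\lambda)$ converges to $n\max_{\pi\in\Pi(\mu_n,\nu_n)}\pi(s_0+\lambda\phi)$. By the reverse Fatou lemma, \eqref{eq:final} holds with the same probability for $\eta=\infty$.

\subsection{Conclusion}

If the value of $\delta$ chosen below exceeds $1/4$, the claimed bound is trivial because $|\phi|\le1$.

For the first statement take $\delta=\delta_t$, and combine~\eqref{eq:final} with $D^-_\delta\le n\,\pi_{n,\eta}(\phi)\le D^+_\delta$. This enclosure also holds for $\eta=\infty$, by passing to the limit.

For the second statement let $\eta=\infty$ and $\delta=\max(\delta_t,\sqrt{\varepsilon/d})$. A coupling $\pi$ as in the theorem satisfies $n\pi(s_0)\ge G(0)-n\varepsilon/2$. Hence $G(\pm2\delta)\ge G(0)-n\varepsilon/2\pm2\delta n\,\pi(\phi)$, and by convexity
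\[
D^-_\delta-\frac{n\varepsilon}{4\delta}\le n\,\pi(\phi)\le D^+_\delta+\frac{n\varepsilon}{4\delta}\,.
\]
Since $\varepsilon/\delta\le d\delta$, inequality~\eqref{eq:final} gives $|\pi(\phi)-\E\pi_n(\phi)|\lesssim d\delta$, as required.

\section{Further proofs}\label{app:further}

\subsection{Proof of Lemma~\ref{lem:disp}}

Let $\Psi^*$ be the convex conjugate of $\Psi$, and put $b(x,y):=\Psi(x)+\Psi^*(y)-x\cdot y$. This is the Bregman divergence of $\Psi^*$ between $y$ and $T(x)$. The Hessian of $\Psi^*$ is bounded above and below on the convex set $\Omega'$, so $b(x,y)$ is comparable to $\|y-T(x)\|^2$.

Since $S_b+S_{s_0}$ does not depend on $\sigma$, we have $\gamma\propto e^{-\beta S_b}$. The entropy of $\gamma$ is at most $\log n!$, and so
\[
\langle S_b\rangle\le\min_\sigma S_b(\sigma)+\frac{\log n!}{\beta}\lesssim n\,W_2^2(T_\#\mu_n,\nu_n)+\frac{n\log n}{\eta}\,.
\]
Both $T_\#\mu_n$ and $\nu_n$ are empirical measures of $\nu$. The triangle inequality gives $\E W_2^2(T_\#\mu_n,\nu_n)\lesssim r_n$, and exchangeability concludes the proof.

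\subsection{Proof of Lemma~\ref{lem:quartic}}

Fix all observations except $X_1=x$. Under $\gamma$, the partner $Y:=Y_{\sigma(1)}$ equals $Y_j$ with probability proportional to $c_je^{\beta x\cdot Y_j}$, where $c_j$ does not depend on $x$. Let $Y'$ be an independent copy of $Y$ under $\gamma$, and put $z:=Y-T(x)$ and $z':=Y'-T(x)$. By~\eqref{eq:omega} and the convexity of $\Omega'$,
\begin{equation}\label{eq:q1}
\var\big(\omega(x,Y)\big)\lesssim\big\langle(\|z\|^2+\|z'\|^2)\,\|z-z'\|^2\big\rangle\,.
\end{equation}

Consider the vector field $\Xi(x,Y):=(z\cdot M(x)z)\,M(x)z$. Differentiating in $x$,
\begin{equation}\label{eq:q2}
\dv\langle\Xi(x,Y)\rangle=\langle\dv_x\Xi(x,Y)\rangle+\frac\beta2\big\langle\big(\Xi(x,Y)-\Xi(x,Y')\big)\cdot(Y-Y')\big\rangle\,.
\end{equation}
We have $|\dv_x\Xi|\lesssim\|z\|^2$, because $T$ and $M$ are $C^1$ and $\|z\|\le1$. For any vectors $p$ and $p'$,
\[
\big(\|p\|^2p-\|p'\|^2p'\big)\cdot(p-p')=\tfrac12\big(\|p\|^2+\|p'\|^2\big)\|p-p'\|^2+\tfrac12\big(\|p\|^2-\|p'\|^2\big)^2\,.
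\]
Taking $p=M^{1/2}z$ and $p'=M^{1/2}z'$ shows that the last term of~\eqref{eq:q2} is at least a constant times $\beta$ times the right-hand side of~\eqref{eq:q1}.

Finally, let $x\in\partial\Omega$. The curve $\lambda\mapsto T^{-1}(T(x)+\lambda z)$, for $\lambda\in[0,1]$, starts at $x$ with velocity $M(x)z$. It stays in $\Omega$ because $\Omega'$ is convex. Hence $M(x)z\cdot N\le0$, and so $\Xi\cdot N\le0$. By the divergence theorem, the integral of~\eqref{eq:q2} over $\Omega$ is nonpositive, whence
\[
\int_\Omega\beta\var\big(\omega(x,Y)\big)\ud x\lesssim\int_\Omega\langle\|z\|^2\rangle\ud x\,.
\]
The density of $\mu$ is bounded above and below. Taking expectations and applying Lemma~\ref{lem:disp} completes the proof.

\end{document}
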